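\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1.2in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}
\newcommand{\MO}{\mathcal{O}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\step}[2]{\medskip\noindent\textbf{Step #1.} \emph{#2}\par\smallskip}

\title{Fano varieties of large index in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X\subset\P^N$ be a smooth $n$-fold in positive characteristic whose
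anticanonical class is $r$ times the hyperplane class. We prove that $X$ is a
complete intersection if $r>(3n+2)/4$ or $r>(N+1)/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the work of Asai and Tanaka \cite{AT}, \cite{Tan}, the list of Fano threefolds
does not depend on the characteristic. In higher dimension, a Fano $n$-fold of index
$r$ is measured by its \emph{coindex} $c:=n+1-r$. This paper classifies
embedded Fano varieties of any coindex $c$ and dimension at least $4c-1$, in every
positive characteristic. No vanishing theorem, lifting or separability is assumed.

\begin{thm}[Subsection \ref{ss-proof}]\label{t-main}
Let $k$ be an algebraically closed field of characteristic $p>0$. Let
$X\subset\P^N_k$ be a smooth projective variety of dimension $n\geq1$ with
$-K_X\equiv rH$, where $H$ is the hyperplane class and $r\in\Z$. Assume one of the
following.
\begin{enumerate}
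\item $4r>3n+2$, or equivalently $n\geq 4c-1$.
\item $2r>N+1$.
\end{enumerate}
Then $X$ is a complete intersection. In particular, $X$ lifts to $W(k)$, and
$H^i(X,\MO_X(m))=0$ for $0<i<n$ and $m\in\Z$.
\end{thm}

The multidegree $(d_i)$ of $X$ in its linear span satisfies $\sum(d_i-1)=c$. So in
case (1) the families correspond to the partitions of $c$, and the list begins as follows.
\begin{center}
\begin{tabular}{ccl}
$c$ & $n$ & Multidegrees\\ \hline
$1$ & $\geq3$ & $(2)$\\
$2$ & $\geq7$ & $(3)$, $(2,2)$\\
$3$ & $\geq11$ & $(4)$, $(2,3)$, $(2,2,2)$\\
$4$ & $\geq15$ & $(5)$, $(2,4)$, $(3,3)$, $(2,2,3)$, $(2,2,2,2)$
\end{tabular}
\end{center}
Neither strict inequality in Theorem \ref{t-main} can be made weak. Indeed, the
Grassmannian $\mathrm{Gr}(2,5)$ and the spinor tenfold have $(n,r,N)=(6,5,9)$ and
$(10,8,15)$. Both give equality in (1) and in (2), and neither is a complete
intersection.

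We deduce Theorem \ref{t-main} from a criterion valid in a wider range.

\begin{thm}[Subsection \ref{ss-crit}]\label{t-main2}
Let $k$ be as above. Let $X\subset\P^N_k$ be a smooth nondegenerate projective variety
of dimension $n$ with $-K_X\equiv rH$ and $2r>n+1$. Then $X$ is a complete
intersection if and only if no hyperplane is tangent to $X$ along a line.
\end{thm}

In characteristic zero, the cases $c=2$ and $c=3$ belong to the classifications of
Fujita \cite{Fuj90} and Mukai \cite{Muk89}. Fujita also treats $c=2$ in positive
characteristic. Our theorems are related to Hartshorne's conjecture on complete
intersections \cite{Har74}. Ionescu and Russo singled out its Fano case, and proved
the conjecture for complex varieties cut out by quadrics \cite{IR13}. Smooth varieties of
fixed degree and large dimension are complete intersections in every characteristic
\cite{ESS21}.

The closest earlier result is due to Fedorov \cite{Fed}. He shows, in every
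characteristic, that a smooth $X$ with $\deg X<\dim X$ is a complete intersection or
$\mathrm{Gr}(2,5)$. By his Lemma 1.3, a counterexample would satisfy
Theorem \ref{t-main}(2). His proof then shows that the full flag bundle of the normal
bundle is Fano, using that the product of $c$ and the codimension is at most about $N$.
Our conditions are linear in these two numbers, and they allow $\deg X$ to be
exponential in $n$.

Our strategy is to split the normal bundle by restricting it to cones of lines, as in
the Babylonian tower theorems \cite{BV74}, \cite{Tyu76}. Three points need new arguments.

(I) \emph{Jumping lines}. Fixing a whole splitting type imposes quadratically many
conditions on a line. We first show that the Chern roots are integers
(Section \ref{s-chern}). We then follow a single conormal vector at a time, which imposes
at most $c$ conditions (Section \ref{s-filt}).

(II) \emph{Inseparability}. The lines on $X$ need not be free. We therefore use only
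lower bounds for the dimensions of families of lines. The price is that our filtration
exists at first only on a Frobenius pullback of the normal bundle.

(III) \emph{Vanishing}. Kodaira vanishing is not available in advance. We show that the
filtration in (II) implies it, and then use it to descend the filtration
(Section \ref{s-van}).

\begin{rem}
In characteristic two, Theorem \ref{t-main}(1) fails if $H$ is only assumed ample, even
if weighted complete intersections are allowed. Waldron and Witaszek \cite{WW} construct
a smooth Fano fourfold with $H^1(X,\MO_X)\neq0$, as a quotient of a $(2,3)$ complete
intersection in the variables $x_0,\dots,x_5,t$. Their Sections 3 and 4 apply unchanged
to the variables $x_0,\dots,x_{n+1},t$ for any even $n\geq4$, with their constant
$\theta$ of degree $n+3$ over $\mathbb F_2$. The result is a smooth $n$-fold with
$H^1(X,\MO_X)\neq0$ and $-K_X\equiv(n-3)L$ for an ample line bundle $L$.

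We do not know whether Theorem \ref{t-main}(1) has a weighted version for base point
free $H$. Nor do we claim that the bound $4c-1$ is optimal for $c\geq4$.
\end{rem}

\section{Preliminaries}

\subsection{Notation}
\begin{enumerate}
\item The ground field $k$ is algebraically closed of characteristic $p>0$. Varieties
are integral, points are closed, and $F$ is the absolute Frobenius morphism.
\item For a smooth $X\subset\P^N$, we write $\N$ for the normal bundle and $\T_x$ for
the embedded tangent space at $x$. A hyperplane is \emph{tangent along} a subset of $X$
if it contains $\T_x$ for each point $x$ of that subset.
\item A \emph{class} on a projective scheme is an element of its operational Chow ring
\cite[Ch.~17]{Ful98}, with complex coefficients. We write $\alpha\equiv0$ if $\alpha$ has
degree zero on every closed subvariety. This is preserved by products, by pullbacks, and
by pushforward along a $\P^1$-bundle. It can be checked after a surjective pullback.
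Pullbacks are often omitted from the notation.
\end{enumerate}

The following results hold in every characteristic.

\begin{thm}\label{t-known}
Let $X\subset\P^N$ be a smooth projective variety of dimension $n\geq1$ and
codimension $e$.
\begin{enumerate}
\item For a prime $l\neq p$, the map $H^i(\P^N,\Q_l)\to H^i(X,\Q_l)$ is bijective for
$i\leq n-e$. Hence every class of codimension $i\leq(n-e)/2$ on $X$ is numerically
proportional to $H^i$.
\item If $n>e$, then $X$ is simply connected.
\item If $X$ is nondegenerate, then the locus along which a hyperplane is tangent has
dimension at most $e-1$.
\item Every section of $\MO(m)$ on the formal completion of $\P^N$ along $X$ comes from
a form of degree $m$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1), see \cite[Theorem 2.2(a) and Remark 2]{Har74}, which uses the hard Lefschetz
theorem \cite{Del80}. For (2), see \cite{FH79}. For (3), see
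\cite[Ch.~I, Corollary 1.8]{Zak93}. In (4), the section is rational by
\cite[Theorem 3.3]{HM68}. Its polar divisor misses $X$, and so it is zero.
\end{proof}

\subsection{Lines}

\begin{nota}\label{n-lines}
Let $X\subset\P^N$ be a smooth projective variety of dimension $n$ with $-K_X\equiv rH$
and $2r>n+1$. Let $M$ be the reduced Hilbert scheme of lines on $X$, which may be
reducible. Let $\pi\colon U\to M$ be the universal line and $\ev\colon U\to X$ the
evaluation morphism. For $x\in X$, set $M_x:=\ev^{-1}(x)_{\rm red}$. This is a closed
subset of the space $\P^{n-1}$ of tangent directions at $x$, whose hyperplane class is
denoted by $\psi$. Let $C_x\subset\T_x$ be the union of the lines on $X$ through $x$.

For a closed subset $B\subset M_x$, let $P_B\to B$ be the family of lines and $\sigma$
the section contracted to $x$. On $P_B$ we have
\begin{equation}\label{e-cone}
\sigma\sim H-\psi,\qquad K_{P_B/B}\sim\psi-2H,\qquad H^2=H\psi.
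\end{equation}
\end{nota}

\begin{lem}\label{l-lines}
In Notation \ref{n-lines}, the following hold.
\begin{enumerate}
\item Each component of $M$ has dimension at least $n+r-3$. Each $M_x$ is nonempty, and
its components have dimension at least $r-2$.
\item If $2r>n+2$, then $\rho(X)=1$.
\item If $\rho(X)=1$, then any two points are joined by a chain of lines of bounded
length.
\end{enumerate}
\end{lem}

\begin{proof}
A curve $C$ with $-K_X\cdot C\leq n+1$ is a line, since $2r>n+1$. So (1) follows from
\cite[II.1.14, II.5.14]{Kol96}.

In (2), any two components of $M_x\subset\P^{n-1}$ meet, because $2(r-2)\geq n-1$. Thus
$U$ and $M$ are connected, and all lines are numerically equivalent. Lines generate the
cone of curves by the cone theorem \cite[III.1.2]{Kol96}. Hence $\rho(X)=1$.

For (3), by \cite[IV.4.16]{Kol96} there is a proper morphism $X^0\to Z^0$ from a dense
open subset of $X$ whose fibres are the classes of points joined by chains of lines, and
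the chains can be taken of bounded length. If $\dim Z^0>0$, a divisor on $Z^0$ gives a
nonzero effective divisor on $X$ disjoint from a line. This contradicts $\rho(X)=1$. So
general pairs of points are joined, and then all pairs are, as $M$ is proper.
\end{proof}

\subsection{Vector bundles and lines}

\begin{dfn}
In Notation \ref{n-lines}, a \emph{model} of $X$ is a projective variety $X'$ together
with a factorisation $U\to X'\to X$ of $\ev$ in which $X'\to X$ is finite and bijective.
We identify the points and lines of $X$ with their lifts to $X'$. A vector bundle $G$ on
$X'$ is \emph{nef on lines of degree $\gamma$} if $G|_\ell$ is nef of degree $\gamma$ for
every line $\ell$. In that case we put
\[
S(\ell,x):=\mathrm{Im}\bigl(H^0(\ell,G^\vee|_\ell)\hookrightarrow G^\vee_x\bigr)
\qquad(x\in\ell).
\]
Its dimension is the number of trivial summands of $G|_\ell$.
\end{dfn}

Since $X$ is normal, $F^j\colon X\to X$ factors as $X\to X'\to X$ for $j\gg0$. We call
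such a map $X\to X'$ a \emph{Frobenius cover}.

\begin{lem}\label{l-KQ}
Let $G$ be a vector bundle on a model, nef on lines of degree $\gamma$. Set
$y:=c_1(\Omega_{U/M}(1))$.
\begin{enumerate}
\item $K_G:=\pi_*(G(-1))$ is a vector bundle of rank $\gamma$ on $M$, and
\begin{equation}\label{e-ch}
\ch(G)=\ch(\pi_*G)-\ch(K_G)\exp(y)\quad\text{on }U.
\end{equation}
Consequently, with the unit $\tau:=-\pi_*\exp(y)=1+\cdots$, we have
\begin{equation}\label{e-K}
\ch(K_G)=\tau^{-1}\,\pi_*\ch(G).
\end{equation}
\item There are a vector bundle $Q$ of rank $\gamma$ on $U$ and a homomorphism
$\partial\colon G^\vee\to Q$ whose kernel at each point $(\ell,x)$ is $S(\ell,x)$.
Moreover, $Q|_{M_x}\simeq K_G^\vee|_{M_x}$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $H^1(\ell,G|_\ell(-1))=0$, the resolution of the diagonal of $\pi$ gives an exact
sequence of vector bundles
\[
0\to\pi^*K_G\otimes\Omega_{U/M}(1)\to\pi^*\pi_*G\to G\to0.
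\]
This proves (1). For (2), let $\pi_1\colon U\times_MU\to U$ be the first projection and
$\sigma$ the diagonal, and pull back $G$ by the second projection. As
$H^0(\ell,G^\vee|_\ell(-x))=0$, the sheaf $Q:=R^1\pi_{1*}(G^\vee(-\sigma))$ is locally
free of rank $\gamma$ and commutes with base change. Take $\partial$ to be the connecting
homomorphism. The last assertion follows from relative duality and \eqref{e-cone}.
\end{proof}

The second part of the next lemma is a standard argument, cf.\ \cite{BdS11}.

\begin{lem}\label{l-chain}
In Notation \ref{n-lines}, assume $\rho(X)=1$.
\begin{enumerate}
\item Let $\delta$ be a class on $X$ with no term of codimension zero. If
$\ev^*\delta\equiv\pi^*\epsilon$ for a class $\epsilon$ on $M$, then $\delta\equiv0$.
\item Assume that $X$ is simply connected. If a vector bundle $W$ on a model $X'$ is
trivial on every line, then it is trivial on some Frobenius cover.
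\end{enumerate}
\end{lem}

\begin{proof}
Fix $x\in X$ and define $q_s\colon T_s\to X'$ as follows, with $X'=X$ in (1). Put
$T_0:=\{x\}$. Let $T_{s+1}$ be the reduced scheme of triples $(t,\ell,x')$ with $t\in T_s$
and $q_s(t),x'\in\ell$, and put $q_{s+1}(t,\ell,x'):=x'$. By Lemma \ref{l-lines}(3), $q_s$
is surjective for $s\gg0$.

(1) On $T_{s+1}$ we have $q_{s+1}^*\delta\equiv\epsilon\equiv q_s^*\delta$. By induction,
$q_s^*\delta\equiv0$ for all $s$.

(2) On $U$ we have $W\simeq\pi^*\pi_*W$. The same induction shows that $q_s^*W$ is
trivial. By Stein factorisation, $W$ is trivial on a normal variety $Y$ that is finite and
surjective over $X'$. We may assume that the field extension $K(Y)/K(X)$ is normal. Let
$\Gamma$ be its automorphism group. Then $Y/\Gamma$ is purely inseparable over $X$, hence
simply connected, and $Y\to X'$ factors through it.

The group $\Gamma$ acts on $H^0(Y,W)$, with kernel $\Gamma_0$ say. An element fixing a
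point of $Y$ acts trivially on the fibre of $W$ there, so it lies in $\Gamma_0$. Hence
$Y/\Gamma_0\to Y/\Gamma$ is \'etale, and $\Gamma_0=\Gamma$. Therefore $W$ is trivial on
$Y/\Gamma$, which is dominated by a Frobenius cover.
\end{proof}

\section{Integrality of Chern roots}\label{s-chern}

\begin{nota}\label{n-G}
In Notation \ref{n-lines}, assume that $\rho(X)=1$ and that $X$ is simply connected. Let
$G$ be a vector bundle of rank $e\geq1$ on $X$, nef on lines of degree $\gamma$, such that
\begin{enumerate}
\item[(a)] $e+\gamma\leq r-1$, and
\item[(b)] $\ch_i(G)$ is numerically proportional to $H^i$ for $i\leq\gamma+1$.
\end{enumerate}
\end{nota}

\begin{prop}\label{p-num}
In Notation \ref{n-G}, there are $g_1,\dots,g_e\in\Z_{\geq0}$ with
$\ch(G)\equiv\sum_i\exp(g_iH)$.
\end{prop}

\begin{proof}
Fix $x\in X$ and a closed subvariety $B\subset M_x$ of dimension $r-2$. Then $P_B$ has
dimension $r-1$, and $H^{r-1}\cdot P_B>0$.

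\step{1}{There are $g_i\in\Z_{\geq0}$ with $c(G)\equiv\prod_{i=1}^e(1+g_iH)$ on $P_B$.}

By (b), \eqref{e-cone} and \eqref{e-K}, the class $\ch_j(K_G|_B)$ is numerically
proportional to $\psi^j$ for $j\leq\gamma$. Since $K_G$ has rank $\gamma$, there are
complex numbers $\beta_j$ such that
$c(K_G|_B)\equiv\prod_{j=1}^\gamma(1+\beta_j\psi)$.

We have $y=\psi-H$ on $P_B$. Restricting \eqref{e-ch} to $\sigma$ gives
$\ch(\pi_*G)=e+\ch(K_G)\exp(\psi)$ on $B$. Hence, on $P_B$,
\[
c(G)\equiv\prod_j\frac{1+(\beta_j+1)\psi}{1+(\beta_j+1)\psi-H}.
\]
Each term of positive degree on the right is divisible by $H$, and $H\psi=H^2$. Thus
$c_i(G)\equiv t_iH^i$ on $P_B$, where
\[
\sum_it_iz^i=\prod_j\frac{1+(\beta_j+1)z}{1+\beta_jz}.
\]
As $G$ has rank $e$, we get $t_i=0$ for $e<i\leq r-1$. Write
$\sum_{i\leq e}t_iz^i=\prod_{i=1}^e(1+g_iz)$ with $g_i\in\mathbb C$. Then
\[
\prod_i(1+g_iz)\prod_j(1+\beta_jz)=\prod_j(1+(\beta_j+1)z)
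\]
holds modulo $z^r$. By (a), it holds exactly.

Let $\mu(t)$ be the number of $j$ with $\beta_j=t$. For $t\neq0$, comparing roots gives
\[
\#\{i\mid g_i=t\}=\mu(t-1)-\mu(t).
\]
If $t\notin\Z_{\geq0}$, then $\mu(t)\leq\mu(t-1)\leq\mu(t-2)\leq\cdots$. As $\mu$ has
finite support, all these numbers vanish, and no $g_i$ equals $t$.

\step{2}{For $G':=\bigoplus_i\MO_X(g_i)$, we have $\ch(G)\equiv\ch(G')$ on $X$.}

Since $\gamma+1\leq r-1$, Step 1 and (b) give $\ch_i(G)\equiv\ch_i(G')$ on $X$ for
$i\leq\gamma+1$. In particular, $K_{G'}$ has rank $\gamma$. By \eqref{e-K}, the bundles
$K_G$ and $K_{G'}$ have numerically equivalent Chern classes in degrees at most $\gamma$,
and hence in all degrees. By \eqref{e-ch}, the pullback of $\ch(G)-\ch(G')$ to $U$ is
numerically equivalent to a class from $M$. We conclude by Lemma \ref{l-chain}(1).
\end{proof}

\section{Filtrations}\label{s-filt}

\subsection{Trivial summands on lines}

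\begin{prop}\label{p-unif}
In Notation \ref{n-lines}, assume $\rho(X)=1$. Let $G$ be a vector bundle of rank
$e\geq1$ on a model $X'$, nef on lines of degree $\gamma$. Assume that
$e+\gamma\leq r-1$ and $\ch(G)\equiv\sum_{i=1}^e\exp(g_iH)$ with $g_i\in\Z_{\geq0}$. Set
$\kappa:=\#\{i\mid g_i=0\}$. Then, for each $x\in X$, the space $S(\ell,x)$ has dimension
$\kappa$ and is independent of $\ell\in M_x$.
\end{prop}

\begin{proof}
Let $\varpi\colon Z\to X'$ be the bundle of one-dimensional subspaces of $G^\vee$. Let
$\MO_Z(-1)\subset G^\vee$ be the tautological subbundle, and put $h:=c_1(\MO_Z(1))$. The
vanishing of $c_e(G^\vee\otimes\MO_Z(1))$ reads
\begin{equation}\label{e-rel}
h^\kappa\prod_{g_i>0}(h-g_iH)\equiv0.
\end{equation}
Consider the reduced closed subscheme
\[
\Lambda:=\{(\ell,x,[v])\in U\times_{X'}Z\mid v\in S(\ell,x)\}.
\]
It is the zero set of the section of $Q\otimes\MO_Z(1)$ induced by $\partial$
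(Lemma \ref{l-KQ}). Let $Y\subset Z$ be its image, and let $Y_x$ be the fibre of $Y$ over
$x$. By Lemma \ref{l-lines}(1), every fibre of $\Lambda\to Y$ has dimension at least
$r-2-\gamma\geq e-1$.

Let $\widetilde\Lambda\to\Lambda$ be the $\P^1$-bundle of choices of a second point
$x'\in\ell$. Let $a\colon\widetilde\Lambda\to Y$ be the map to $(x,[v])$. Since $\partial$
kills $\MO_Z(-1)$ on $\Lambda$, the vectors $v$ extend along the lines to a homomorphism
$a^*\MO_Z(-1)\to G^\vee$ on $\widetilde\Lambda$, where $G^\vee$ is pulled back by $x'$. It
vanishes nowhere, because $G$ is nef on lines. It therefore defines a morphism
$b\colon\widetilde\Lambda\to Y$ lying over $x'$, with
\[
b^*h=a^*h.
\]
The map $(a,b)$ is injective where $x'\neq x$, since two points determine the line.

\step{1}{Let $T$ be a projective variety of dimension $D$ with a morphism to $Z$. If
$h^jH^{D-j}\cdot T=0$ for all $j>D-e$, then the same holds for all $j\geq\kappa$.}

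Let $\kappa\leq j\leq D-e$. Multiply \eqref{e-rel} by $h^{j-\kappa}H^{D-j-e+\kappa}$. This
expresses $h^jH^{D-j}$ in terms of monomials with higher powers of $h$. The assertion
follows by descending induction on $j$.

\step{2}{Every component of every $Y_x$ has dimension at most $\kappa-1$.}

Let $\Sigma$ be such a component, of dimension $s$. Some component $T$ of $a^{-1}(\Sigma)$
dominates $\Sigma$ and has dimension $D\geq s+e$. Map $T$ to $Z$ by $b$. As $b^*h=a^*h$
comes from $\Sigma$, we have $h^j=0$ on $T$ for $j>s$. On the other hand, $h$ is ample on
$\Sigma$ and $(a,x')\colon T\to\Sigma\times X$ is generically injective. Hence
$h^sH^{D-s}\cdot T>0$, and Step 1 gives $s<\kappa$.

In particular, $\dim S(\ell,x)\leq\kappa$ always. From now on we may assume $\kappa\geq1$.

\step{3}{Every $Y_x$ is nonempty of dimension $\kappa-1$.}

Take a closed subvariety $B\subset M_x$ of dimension $r-2$. By \eqref{e-K}, $K_G|_B$ has
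numerically the same Chern classes as the corresponding bundle for $\bigoplus\MO(g_i)$.
The latter has Chern roots $j\psi$ with $0\leq j<g_i$. Since $Q|_B\simeq K_G^\vee|_B$, on
$B\times\varpi^{-1}(x)=B\times\P^{e-1}$ we get
\[
c_\gamma(Q\otimes\MO_Z(1))\equiv
h^{e-\kappa}\prod_{g_i>0}\ \prod_{j=1}^{g_i-1}(h-j\psi).
\]
Its product with $h^{\kappa-1}\psi^{r-2-\gamma+e-\kappa}$ has degree
$\pm\deg B\cdot\prod_{g_i>0}(g_i-1)!$, which is nonzero. So $\Lambda$ meets
$B\times\Pi$ for every linear subspace $\Pi\subset\P^{e-1}$ of codimension $\kappa-1$.
Thus $Y_x$ meets every such $\Pi$, and Step 2 gives the assertion.

\medskip
By Step 3, $Y$ has a component $Y_0$ of dimension $D:=n+\kappa-1$, and $Y_0$ surjects onto
$X'$.

\step{4}{$h^\kappa H^{n-1}\cdot Y_0=0$.}

Choose a component $T$ of $a^{-1}(Y_0)$ that dominates $Y_0$ and has dimension $D+f$ with
$f\geq e$. It is a $\P^1$-bundle over a subvariety of $\Lambda$, and $a=b$ on its section
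$x'=x$. So the irreducible set $b(T)\subset Y$ contains $Y_0$, and hence equals $Y_0$.

Let $A$ be an ample class on $Y_0$. Since $(a,b)$ is generically injective on $T$, we have
$b_*(a^*A^f\cap[T])=\lambda[Y_0]$ with $\lambda>0$. For $j>D-f$, we have
$a^*A^f\cdot b^*h^j=a^*(A^fh^j)=0$. Therefore $h^jH^{D-j}\cdot Y_0=0$ for all $j>D-e$, and
Step 1 applies.

\step{5}{For every line $\ell$ and every $x\in\ell$, the fibre of $Y_0$ over $x$ is the
projectivisation of $S(\ell,x)$.}

Pull back $Z$ to a Frobenius cover $\widetilde X\to X'$. Then $\widetilde X$ and
$\widetilde Z$ are smooth, and $\rho(\widetilde X)=1$. Let $\widetilde Y_0$ and
$\widetilde\ell$ be the reduced preimages of $Y_0$ and $\ell$. The curve $\widetilde\ell$ is
numerically proportional to $H^{n-1}$. So Step 4 and the projection formula give
\[
h^\kappa\cdot[\widetilde Y_0]\cdot\varpi^*[\widetilde\ell]=0.
\]
Each component of $\widetilde Y_0\cap\varpi^{-1}(\widetilde\ell)$ has dimension at least
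$\kappa$, as $\widetilde Z$ is smooth, and at most $\kappa$, by Step 2. The intersection is
thus proper, and all its multiplicities are positive. Since $h$ is nef on
$\varpi^{-1}(\ell)$, each component $\Sigma$ of $Y_0\cap\varpi^{-1}(\ell)$ satisfies
$\dim\Sigma=\kappa$ and $h^\kappa\cdot\Sigma=0$.

Write $G|_\ell=\MO^{\oplus\kappa'}\oplus G_+$ with $G_+$ ample or zero. The linear system
$|h|$ maps $\varpi^{-1}(\ell)$ onto a cone over a rational normal scroll (a linear space if
$G_+=0$). It is injective outside the subbundle $\ell\times\P^{\kappa'-1}$ given by
$H^0(\ell,G^\vee|_\ell)$. Hence $\Sigma\subset\ell\times\P^{\kappa'-1}$. As
$\kappa'\leq\kappa$, we obtain $\kappa'=\kappa$ and
$Y_0\cap\varpi^{-1}(\ell)=\ell\times\P^{\kappa-1}$. This proves Step 5 and the proposition.
\end{proof}

\subsection{The filtration of a Frobenius pullback}

\begin{thm}\label{t-filt}
In Notation \ref{n-G}, there are a power $q=p^j$ and a finite filtration by subbundles
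\[
F^{j*}G=G^0\supset G^1\supset G^2\supset\cdots\supset0
\]
such that each $G^a/G^{a+1}$ is a direct sum of copies of $\MO_X(qa)$.
\end{thm}

\begin{proof}
Let $g_i$ be as in Proposition \ref{p-num}. We construct models
$X=X_0\leftarrow X_1\leftarrow\cdots$ and subbundles $G^a$ of $G$ on $X_a$ such that
$G^a(-a)$ is nef on lines and
\[
\ch(G^a(-a))\equiv\sum_{g_i\geq a}\exp((g_i-a)H).
\]
Start with $G^0:=G$, and suppose that $G^a\neq0$ has been constructed. The sum of the rank
and the degree of $G^a(-a)$ is at most $e+\gamma$, so Proposition \ref{p-unif} applies
to it.

The spaces $S(\ell,x)$ have constant dimension $\kappa$, and $M$ is reduced. By Grauert's
theorem they form a subbundle on $U$. This gives a morphism from $U$ to the Grassmann bundle
of $\kappa$-dimensional subspaces of $G^a(-a)^\vee$ over $X_a$. Let $X_{a+1}$ be its reduced
image. Since $S(\ell,x)$ is independent of $\ell$, the map $X_{a+1}\to X_a$ is bijective. So
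$X_{a+1}$ is a model.

On $X_{a+1}$, the dual of the tautological subbundle gives an exact sequence
\[
0\to G^{a+1}(-a)\to G^a(-a)\to W\to0.
\]
On each line, $W$ is trivial and $G^{a+1}(-a)$ has only positive summands. By
Lemma \ref{l-chain}(2), $W$ is trivial on a Frobenius cover. In particular
$\ch(W)\equiv\kappa$, and $G^{a+1}$ has the required properties.

We have $G^a=0$ for $a>\max g_i$. It remains to pull everything back to a sufficiently high
Frobenius cover.
\end{proof}

\section{Vanishing and descent}\label{s-van}

\subsection{A vanishing theorem}

\begin{dfn}
Let $X\subset\P^N$ be a smooth projective variety. A vector bundle $G$ on $X$ is
\emph{negative} (resp.\ \emph{seminegative}) if some $F^{j*}G$ has a filtration by
subbundles whose successive quotients are of the form $\MO_X(m)$ with $m<0$ (resp.\
$m\leq0$).
\end{dfn}

Both properties are preserved by $F^*$. Divided powers $D^uG$ of a seminegative bundle are
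seminegative. The tensor product of a negative bundle and a seminegative one is negative.

The proof below is modelled on Raynaud's argument in \cite{DI87}. An induction on the
cohomological degree replaces the lifting to $W_2(k)$.

\begin{thm}\label{t-van}
Let $X\subset\P^N$ be a smooth projective variety of dimension $n$ such that $\N^\vee$ is
negative. Then $H^a(X,G\otimes\Omega_X^b)=0$ for every negative $G$ and all $a+b<n$.
\end{thm}

\begin{proof}
Let $\mathcal A$ be the finite set of the seminegative bundles $(D^u\N^\vee)(-t)$ with
$0\leq u,t\leq n$. The conormal and Euler sequences give exact sequences
\begin{gather*}
0\to D^b\N^\vee\to D^{b-1}\N^\vee\otimes\Omega^1_{\P^N}|_X\to\cdots\to
\Omega^b_{\P^N}|_X\to\Omega_X^b\to0,\\
0\to\Omega^t_{\P^N}|_X\to\MO_X(-t)^{\oplus\binom{N+1}{t}}\to\cdots\to
\MO_X(-1)^{\oplus(N+1)}\to\MO_X\to0.
\end{gather*}
They imply the following, for any vector bundle $G$.
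\begin{enumerate}
\item[$(*)$] If $H^a(G\otimes\Omega_X^b)\neq0$, then $H^{i}(G\otimes A)\neq0$ for some
$i\leq a+b$ and some $A\in\mathcal A$.
\end{enumerate}
So it suffices to treat $b=0$. Suppose that $H^i(G)\neq0$ for some negative $G$ and some
$i<n$, and take $i$ minimal among all such pairs.

Consider the complex $G\otimes F_*\Omega_X^\bullet$. By the Cartier isomorphism, there is a
spectral sequence
\[
E_2^{a,b}=H^a(G\otimes\Omega^b_X)\Longrightarrow
\mathbb H^{a+b}(G\otimes F_*\Omega_X^\bullet).
\]
By $(*)$ and the minimality of $i$, the terms of total degree $i-1$ vanish. Hence
$E_2^{i,0}=H^i(G)$ injects into $\mathbb H^i$, which is therefore nonzero. The stupid
filtration then shows that $H^{i-b}(F^*G\otimes\Omega_X^b)\neq0$ for some $b$. By $(*)$ and
minimality again, $H^i(F^*G\otimes A_1)\neq0$ for some $A_1\in\mathcal A$.

The bundle $F^*G\otimes A_1$ is negative, so we can repeat this. For each $s$, we get
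$H^i(G_s)\neq0$ for a bundle
\[
G_s=F^{s*}G\otimes F^{(s-1)*}A_1\otimes\cdots\otimes F^*A_{s-1}\otimes A_s,
\qquad A_1,\dots,A_s\in\mathcal A.
\]
Fix $j$ such that $F^{j*}G$ and all $F^{j*}A$, $A\in\mathcal A$, are filtered as in the
definition. Let $s>j$, and let $B_s$ be the product of the last $j$ factors of $G_s$. Then
$G_s$ is filtered by bundles $B_s(m)$ with $m\leq-p^{s-j}$. Only finitely many bundles occur
as $B_s$. Since $i<n$, Serre duality and Serre vanishing give $H^i(G_s)=0$ for $s\gg0$.
This is a contradiction.
\end{proof}

\subsection{A criterion for complete intersections}

The next result is a version of Faltings' criterion \cite{Fal81} up to Frobenius. For a
different criterion in positive characteristic, see \cite[Sections 3 and 5]{Fed}.

\begin{prop}\label{p-ci}
Let $X\subset\P^N$ be a smooth Fano variety of dimension $n\geq2$ with $2n\geq N$. Assume
that for some $q=p^j$ there is a finite filtration by subbundles
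\[
F^{j*}\N=\N^1\supset\N^2\supset\cdots\supset0
\]
such that each $\N^a/\N^{a+1}$ is a direct sum of copies of $\MO_X(qa)$. Then $X$ is a
complete intersection.
\end{prop}

\begin{proof}
The bundle $\N^\vee$ is negative, so Theorem \ref{t-van} applies. In particular
$H^1(\N^\vee)=0$. As $H^0(\Omega^1_{\P^N}|_X)=0$, we get $H^0(\Omega^1_X)=0$.

\step{1}{We may take $j=0$.}

Assume $j\geq1$. The canonical connection on $F^{j*}\N=F^*(F^{(j-1)*}\N)$ induces
$\MO_X$-linear maps
\[
\N^a\to(F^{j*}\N/\N^a)\otimes\Omega^1_X.
\]
They vanish by Theorem \ref{t-van}, because $(\N^a)^\vee\otimes(F^{j*}\N/\N^a)$ is negative.
By Cartier descent \cite[Theorem 5.1]{Kat70}, we have $\N^a=F^*\mathcal M^a$ for subbundles
$\mathcal M^a\subset F^{(j-1)*}\N$.

Put $V_a:=(\mathcal M^a/\mathcal M^{a+1})(-qa/p)$. Then $F^*V_a$ is trivial. Since
$H^0(\Omega_X^1)=0$, a trivial bundle carries only the trivial connection. So $V_a$ is
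trivial, again by Cartier descent. Thus $j$ can be replaced by $j-1$.

\step{2}{If $j=0$, then $X$ is a complete intersection.}

Now $\omega_X\simeq\MO_X(-r)$ for some $r>0$. Theorem \ref{t-van} gives $H^1(\MO_X(m))=0$
for $m<0$. For $m\geq0$, this group is dual to $H^{n-1}(\MO_X(-m-r))$, which vanishes as
well. Hence the filtration splits, say $\N\simeq\bigoplus_{i=1}^{N-n}\MO_X(d_i)$.

Let $I$ be the ideal sheaf of $X$. Each $I^t/I^{t+1}$ is a direct sum of line bundles
$\MO_X(m)$, so all its twists have vanishing $H^1$. The section of $(I/I^2)(d_i)$ given by
the $i$-th summand therefore lifts to the formal completion. By Theorem \ref{t-known}(4), it
comes from a form $f_i$ of degree $d_i$.

The $f_i$ generate $I/I^2$, so $X$ is an open and closed subscheme of
$\{f_1=\cdots=f_{N-n}=0\}$. Every component of this scheme has dimension at least $n$, and
so meets $X$, as $2n\geq N$. Hence the scheme equals $X$.
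\end{proof}

\section{Fano varieties of large index}

\begin{nota}\label{n-E}
In Notation \ref{n-lines}, assume that $X$ is nondegenerate. Set $e:=N-n$, $c:=n+1-r$ and
$E:=\N(-1)$. The inequality $2r>n+1$ means $2c\leq n$, or equivalently $c\leq r-1$.

The dual $E^\vee$ is the subbundle of $H^0(\P^N,\MO(1))\otimes\MO_X$ whose fibre at $x$
consists of the linear forms vanishing on $\T_x$. By adjunction, $c_1(E)\equiv cH$. Thus $E$
is nef on lines of degree $c$. The nonzero elements of $H^0(\ell,E^\vee|_\ell)$ are the
equations of the hyperplanes tangent along $\ell$.
\end{nota}

\subsection{Proof of Theorem \ref{t-main2}}\label{ss-crit}

If $X$ is a nondegenerate complete intersection, then $E$ is a direct sum of ample line
bundles. So no hyperplane is tangent along a line.

Conversely, assume that there is no such hyperplane. We may assume $e\geq2$. Every summand
of $E|_\ell$ is positive, so $G:=\N(-2)$ is nef on lines of degree $\gamma=c-e\geq0$. We
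check the conditions of Notation \ref{n-G}.

We have $n\geq2c\geq2e\geq e+2$. By Theorem \ref{t-known}(1)(2), $\rho(X)=1$ and $X$ is
simply connected. Condition (a) holds since $e+\gamma=c\leq r-1$. Condition (b) follows from
Theorem \ref{t-known}(1) and
\[
2(\gamma+1)=2c-2e+2\leq n-e.
\]
Twist the filtration of Theorem \ref{t-filt} by $\MO_X(2q)$. We obtain a filtration of
$F^{j*}\N$ as in Proposition \ref{p-ci}, with $\N^1=\N^2$. Hence $X$ is a complete
intersection. \qed

\subsection{Hyperplanes tangent along a line}

\begin{lem}\label{l-contact}
In Notation \ref{n-E}, let $V$ be a hyperplane tangent along a line through a point $w$.
Then $V$ is tangent along an irreducible cone $R\subset X$ with vertex $w$ and
$\dim R\geq n-2c$.
\end{lem}

\begin{proof}
Let $v\in E_w^\vee$ be an equation of $V$, and apply Lemma \ref{l-KQ}(2) to $E$. The lines
through $w$ along which $V$ is tangent form the zero set of the section $\partial(v)$ of
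$Q|_{M_w}$. This set is nonempty, so it has a component of dimension at least $r-2-c$. The
lines of this component sweep out a cone of dimension at least $r-1-c=n-2c$.
\end{proof}

\begin{prop}\label{p-notan}
In Notation \ref{n-E}, assume $n\geq2$ and $n\geq4c-1$. Then no hyperplane is tangent to $X$
along a line.
\end{prop}

\begin{proof}
Suppose otherwise, and take $V$, $w$ and $R$ as in Lemma \ref{l-contact}. Consider the closed
set $D:=\bigcup_{z\in C_w}C_z$.

\step{1}{$D\subset V$. In particular, $\dim D\leq n-1$.}

Let $y\in D$. If $y\in C_w$, then $y\in\T_w\subset V$. Assume $y\notin C_w$. Then the line
$\overline{wy}$ is not contained in $X$, while some reducible conic on $X$ passes through $w$
and $y$.

The Hilbert scheme of $X$ has dimension at least $2r+n-3$ at this conic
\cite[II.1.14]{Kol96}. Hence there is an irreducible complete family of conics on $X$ through
$w$ and $y$ of dimension at least
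\[
(2r+n-3)+2-2n=n-2c+1.
\]
A plane through $\overline{wy}$ is not contained in $X$, so it contains only finitely many
of these conics. Thus a point outside $\overline{wy}$ lies on only finitely many of them.
Every component of their union $\Sigma$ therefore has dimension at least $n-2c+2$. Since $X$
is smooth and $w\in R\cap\Sigma$,
\[
\dim_w(R\cap\Sigma)\geq(n-2c)+(n-2c+2)-n\geq1.
\]
So a conic $C\subset X$ passes through $w$, $y$ and a point $z\in R\setminus\{w\}$.

If $C$ is smooth, then $V$ is tangent to $C$ at $w$ and at $z$, and so $C\subset V$.
Otherwise $C=\ell_1\cup\ell_2$ with $w\in\ell_1$ and $y\in\ell_2$. If $z\in\ell_1$, then
$\ell_1\subset R$, because $R$ is a cone with vertex $w$. So $\ell_2$ contains a point $z'$
of $R$, whichever line $z$ lies on. Then $\ell_2\subset\T_{z'}\subset V$. In all cases
$y\in V$.

\step{2}{If $u\in D$, then $C_u\subset D$.}

By Lemma \ref{l-lines}(1), each component of each $C_x$ has dimension at least $n-c$.
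Likewise, each component of $\Gamma:=\{(x,x')\mid x'\in C_x\}\subset X\times X$ has dimension
at least $2n-c$. So each component of $\Gamma\cap(C_w\times X)$ has dimension at least
$2n-2c$. The second projection maps this set onto $D$, with fibre $C_w\cap C_u$ over $u$. By
Step 1,
\[
\dim(C_w\cap C_u)\geq n-2c+1.
\]
Let $y\in C_u$. Then $C_y\cap C_u$ contains $u$, so it has dimension at least $n-2c$. Both
intersections lie in $\T_u\simeq\P^n$. Their dimensions add up to at least $2n-4c+1\geq n$,
so they meet. Hence $C_w\cap C_y\neq\emptyset$, which means $y\in D$.

\medskip
The assumptions give $2r\geq(3n+3)/2>n+2$. By Lemma \ref{l-lines}(2)(3), any two points of
$X$ are joined by a chain of lines. Step 2 then gives $D=X$, contradicting Step 1.
\end{proof}

\subsection{Proof of Theorem \ref{t-main}}\label{ss-proof}

Both conditions imply $2r>n+1$, and both are preserved when $\P^N$ is replaced by the linear
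span of $X$. If $n=1$, then $X$ is a line. So we may use Notation \ref{n-E} with $n\geq2$. By
Theorem \ref{t-main2}, it is enough to show that no hyperplane is tangent along a line.

In case (1), this is Proposition \ref{p-notan}. In case (2), we have $n-2c\geq e$. By
Lemma \ref{l-contact}, such a hyperplane would be tangent along a subvariety of dimension at
least $e$. This contradicts Theorem \ref{t-known}(3); compare \cite[Lemma 1.3]{Fed}. \qed

\end{document}
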